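\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\vskip.1in\noindent{\bf Step #1}}

\begin{document}

\title[Pinched spheres with only hyperbolic closed geodesics]
{Pinched spheres of every dimension with only hyperbolic closed geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Given $n\geq 2$ and $\eps>0$, we construct a Riemannian metric of class $C^2$ on $S^n$ which is $C^1$-close to the round metric, whose sectional curvature lies between $\frac14-\eps$ and $\frac94+\eps$, and all of whose closed geodesics are hyperbolic. Hence, in the class $C^2$, no pinching constant below $\frac19$ forces a nonhyperbolic closed geodesic. Each of the bounds $\frac14$ and $\frac94$ is optimal among metrics which are $C^0$-close to the round one.
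\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction and main results}

A closed geodesic is {\em hyperbolic} if its linearized Poincar\'e map has no eigenvalue on the unit circle. In negative curvature all closed geodesics are hyperbolic. The idea that positive curvature should produce a nonhyperbolic one goes back to Poincar\'e~\cite{Po}, who asserted that every convex surface carries a simple closed geodesic of this kind. Grjuntal found a counterexample to this assertion, but it controls only the simple closed geodesics; see the introduction of \cite{CO}. On the positive side, Thorbergsson~\cite{Th} and Ballmann, Thorbergsson and Ziller~\cite{BTZ} obtained nonhyperbolic closed geodesics from pinching conditions, for instance from $\frac14<\sec\leq 1$ on $S^n$. Contreras and Oliveira~\cite{CO} proved that the metrics on $S^2$ with an elliptic closed geodesic are $C^2$-dense. These results do not decide whether positive curvature alone forces a nonhyperbolic closed geodesic on $S^n$, or how much pinching is needed.

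In 2026 the corresponding question for convex energy levels was answered in the class $C^2$. Shibata~\cite{Sh} constructed a strictly convex $C^2$ hypersurface in $\R^4$ with only hyperbolic closed characteristics. Wang~\cite{Wa} extended this to $\R^{2n}$ and to nonreversible Finsler metrics on $S^n$. Their perturbations are localized in phase space and do not yield Riemannian metrics.

The goal of this paper is to answer the Riemannian question in the class $C^2$, in every dimension, and to determine the exact curvature bounds which force a nonhyperbolic closed geodesic near the round metric.

\subsection{Some background}

A metric of class $C^2$ has continuous curvature and a geodesic flow of class $C^1$, so both pinching and hyperbolicity make sense. We write $g_*$ for the round metric of curvature $1$ on $S^n$ and use it to define all $C^k$-norms. The curvature operator of $g$ on $\Lambda^2TS^n$ is denoted by $\RR_g$, with $\RR_{g_*}=I$. Bounds on $\RR_g$ imply the same bounds on the sectional curvature. {\em Throughout the paper $m=n-1$.}

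We use the following technique. An elliptic orbit can be made hyperbolic by moving its eigenvalues to $-1$ inside a thin tube; as long as the eigenvalue $1$ is avoided, the orbits created in the process are at least about twice as long. Colin, Ghiggini and Honda~\cite[Theorem~2.5.2]{CGH} eliminated in this way the elliptic orbits of a three-dimensional Reeb flow up to any given period. Shibata~\cite{Sh} showed that an orbit of period $T$ costs only $O(1/T)$ in the $C^2$-norm if a logarithmic cutoff is used, so that the process converges when the periods are treated in dyadic blocks. Wang~\cite[Lemma~2.1]{Wa} proved the required linear estimate for general Hamiltonian perturbations in all dimensions. The realization of a whole path of linearizations by a local perturbation is also the idea behind Gourmelon's version of Franks' lemma~\cite{Go}.

\subsection{Main result}

Our main result is the following:

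\begin{thm}\label{thm: main}
For every $n\geq 2$ and $\eps>0$ there is a Riemannian metric $g$ of class $C^2$ on $S^n$ such that:
\begin{enumerate}
\item $\|g-g_*\|_{C^1}<\eps$;
\item $\frac14-\eps<\RR_g<\frac94+\eps$, and hence $\frac14-\eps<\sec_g<\frac94+\eps$; and
\item every closed geodesic of $g$ is hyperbolic.
\end{enumerate}
\end{thm}

Neither constant can be improved, even if the other bound is dropped and $C^1$-closeness is weakened to $C^0$-closeness:

\begin{thm}\label{thm: sharp}
For every $n\geq2$ and $0<\eps<1$ there is a $C^0$-neighborhood of $g_*$ with the following property: if a $C^2$ metric $g$ in this neighborhood satisfies either $\sec_g\geq\frac14+\eps$ or $\sec_g\leq\frac94-\eps$, then $g$ has a nonhyperbolic closed geodesic whose length is within $\eps$ of $2\pi$.
\end{thm}

After rescaling, Theorem~\ref{thm: main} and the first half of its proof (Proposition~\ref{prop: short}) give:

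\begin{cor}\label{cor: pinching}
Let $n\geq 2$ and $0<\delta<\frac19$.
\begin{enumerate}
\item $S^n$ has a $C^2$ metric with $\delta<\sec<1$ and only hyperbolic closed geodesics.
\item For every $L>0$, $S^n$ has a smooth metric with $\delta<\sec<1$ whose closed geodesics of length at most $L$ are all hyperbolic.
\end{enumerate}
\end{cor}

\begin{rmk}
Our method does not give a smooth metric in Theorem~\ref{thm: main}; for smooth metrics we only obtain hyperbolicity up to a prescribed length. Also, $\frac19$ is shown to be optimal only near the round metric. We do not determine the best pinching constant among all metrics on $S^n$.
\end{rmk}

\subsection{Outline of proof}

Along a closed geodesic we change the curvature term $K$ of the Jacobi equation $q''+Kq=0$, following a path of nondegenerate equations which ends at a hyperbolic one. There are two difficulties which the results of \cite{Sh,Wa} do not cover.

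The first is that only $K$ may be changed, and not the whole linear Hamiltonian system. We prove that a change of size $O(1/T)$ is still enough for a geodesic of length $T$. The proof builds an invariant Lagrangian subspace of Jacobi fields step by step, applying Krein theory to the symplectic reduction at each step.

The second is that this estimate is useless for short geodesics, where it exceeds the curvature itself. Moreover, the bounds $\frac14$ and $\frac94$ are already reached by the geodesics of length close to $2\pi$, so the later generations have no room to accumulate errors. We therefore confine $K$ between two fixed scalar {\em barriers} $k_-\approx\frac14$ and $k_+\approx\frac94$, which are themselves hyperbolic. We show that the nondegenerate equations of a given Morse index between the barriers form a connected set, and that this set contains a hyperbolic equation. The geodesics created by a perturbation again lie between the barriers, so the procedure can be repeated with no further loss of curvature. Once a large length $L$ is reached, the first estimate finishes the construction at a total cost of $O(1/L)$.

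\subsection{Organization of the paper}

In Section~\ref{section: Jacobi} we fix notation and recall some standard facts. Section~\ref{section: deformations} contains the two linear deformation results. In Section~\ref{section: realization} we realize a linear deformation by a change of metric. Theorem~\ref{thm: main} is proved in Section~\ref{section: construction} and Theorem~\ref{thm: sharp} in Section~\ref{section: optimality}.

\section{Jacobi systems and closed geodesics}\label{section: Jacobi}

In this section we describe the linear data attached to a closed geodesic.

\subsection{Definitions}

Let $\Sym_m$ be the space of real symmetric $m\times m$ matrices, with the operator norm.

\begin{defn}
A {\em Jacobi system} is a triple $(T,O,K)$ consisting of a {\em period} $T>0$, a {\em holonomy} $O\in \mathrm{O}(m)$, and a {\em potential} $K\in L^\infty([0,T],\Sym_m)$.
\end{defn}

We extend $K$ to $\R$ by $K(t+T)=OK(t)O^{-1}$ and write $\|K\|$ for its $L^\infty$-norm. A function $q:\R\to\R^m$ is {\em periodic} if $q(t+T)=Oq(t)$. The solutions of
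$$q''+Kq=0$$
form a space with the symplectic form $\omega(q,r)=\langle q,r'\rangle-\langle q',r\rangle$, which we identify with $\R^{2m}$ via $q\mapsto(q(0),q'(0))$. Both $\omega$ and $\langle\cdot,\cdot\rangle$ are extended complex bilinearly. The {\em monodromy} is the symplectic map $(Pq)(t)=O^{-1}q(t+T)$. It depends continuously on $O$ and on $K\in L^1$. The system is {\em nondegenerate} if $1$ is not an eigenvalue of $P$, and {\em hyperbolic} if no eigenvalue has modulus $1$.

\begin{defn}
An {\em admissible deformation} of $(T,O,K)$ is a continuous path $B_s\in L^\infty([0,T],\Sym_m)$, $s\in[0,1]$, such that $B_0=0$ and $(T,O,K+B_s)$ is nondegenerate for all $s$ and hyperbolic for $s=1$. Its {\em size} is $\max_s\|B_s\|$.
\end{defn}

\subsection{The index}

Let $\lambda_1(K)\leq\lambda_2(K)\leq\dots$ be the eigenvalues of the self-adjoint operator $A_K=-\frac{d^2}{dt^2}-K$ on periodic functions. They are continuous in $O$ and $K$, and nonincreasing in $K$ by the min-max principle. The {\em index} $\ind(T,O,K)$ is the number of negative eigenvalues. The system is nondegenerate if and only if $\ker A_K=0$. For $a>0$, the {\em rescaled} system $(T/a,O,a^2K(a\,\cdot))$ has the same index and a conjugate monodromy.

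The first part of the next lemma is due to Bott~\cite{Bo}.

\begin{lemma}\label{lemma: index}
Let $(T,O,K)$ be hyperbolic of index $i$. Then:
\begin{enumerate}
\item its $k$th iterate $(kT,O^k,K)$ is hyperbolic of index $ki$;
\item if $K\geq\delta\geq0$, then $i\geq mT\sqrt\delta/\pi$;
\item if $K\leq\Delta$ with $\Delta\geq0$, then $i\leq mT\sqrt\Delta/\pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $|z|=1$, the operator $A_K$ on functions with $q(t+T)=zOq(t)$ has no kernel, so its index does not depend on $z$. The complexified operator of the $k$th iterate is the direct sum of these operators over $z^k=1$. This gives (1).

For the constant potential $\delta$, the eigenvalues of the $k$th iterate are
$$\Big(\frac{\theta_j+2\pi l}{kT}\Big)^2-\delta,\qquad j=1,\dots,m,\quad l\in\Z,$$
where the $\theta_j$ are the arguments of the eigenvalues of $O^k$. The number of negative ones is $mkT\sqrt\delta/\pi+O(1)$. Now (2) follows from (1) and monotonicity by letting $k\to\infty$, and (3) is proved in the same way.
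\end{proof}

\subsection{Compactness}\label{subsection: compactness}

Closed geodesics have unit speed and need not be prime. Let $\gamma$ be a closed geodesic of length $\ell$ of a $C^2$ metric $g$ on $S^n$. A parallel orthonormal frame of the normal bundle determines a Jacobi system $(\ell,O_\gamma,K_\gamma)$, with $K_\gamma=R(\cdot,\gamma')\gamma'$, whose monodromy is the linearized Poincar\'e map and whose index is the Morse index of $\gamma$. With respect to the splitting
\begin{equation}\label{eqn: splitting}
\Lambda^2TS^n=(\gamma'\wedge\gamma'^\perp)\oplus\Lambda^2\gamma'^\perp,
\end{equation}
the potential $K_\gamma$ is the first diagonal block of $\RR_g$.

\begin{lemma}\label{lemma: compactness}
Let $g_j$ and $g$ be $C^2$ metrics with $g_j\to g$ in $C^1$, and let $\beta_j$ be closed geodesics of $g_j$ of bounded length. Then a subsequence converges in $C^1$ to a closed geodesic of $g$, and the lengths and holonomies converge. If $g_j\to g$ in $C^2$, then the potentials and monodromies also converge.
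\end{lemma}

\begin{proof}
The Christoffel symbols converge uniformly in a fixed finite atlas. Hence the $\beta_j$ have uniformly bounded coordinate accelerations, and in particular their lengths are bounded away from zero. We apply the Arzel\`a-Ascoli theorem and pass to the limit in the equations for geodesics, for parallel fields and, in the $C^2$ case, for Jacobi fields.
\end{proof}

Let $\mu(\gamma)$ be the minimum of $\big|\log|z|\big|$ over the eigenvalues $z$ of the monodromy, and define
$$\mu(g,L)=\inf\{\mu(\gamma)~|~\gamma\mbox{ is a closed geodesic of $g$ of length}\leq L\}\in[0,\infty].$$
By Lemma~\ref{lemma: compactness}, $\mu(g,L)>0$ if and only if all closed geodesics of length $\leq L$ are hyperbolic, and $\mu(\cdot,L)$ is lower semicontinuous in the $C^2$-topology.

A smooth metric is {\em bumpy} if all its closed geodesics are nondegenerate. It then has finitely many closed geodesics of length $\leq L$, up to reparametrization, for every $L$. We use the bumpy metric theorem of Abraham and Anosov~\cite{An}: {\em the bumpy metrics on a closed manifold are dense in the $C^\infty$-topology.}

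\section{Deformations of Jacobi systems}\label{section: deformations}

The goal of this section is to construct admissible deformations, first of small size when the period is long (Proposition~\ref{prop: Krein}) and then between two barriers (Proposition~\ref{prop: barriers}).

\subsection{Isotropic subspaces}

Let $E$ be an isotropic space of solutions and $E^\omega$ its symplectic orthogonal. We write $E(t)=\{q(t)~|~q\in E\}\subset\R^m$ and let $\Pi(t)$ be the orthogonal projection onto $E(t)^\perp$. The projections $\Pi r$, $r\in E^\omega$, are the fields which appear in Wilking's transversal Jacobi equation~\cite{Wi}.

\begin{lemma}\label{lemma: isotropic} $\mbox{}$
\begin{enumerate}
\item The evaluation $E\to E(t)$ is injective except at isolated values of $t$.
\item If $r\in E^\omega$ and $\Pi r=0$ almost everywhere on an interval, then $r\in E$.
\item There is a constant $c=c(m)>0$ such that, if $\|K\|\leq4$, then
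$$\int_a^{a+1}|\Pi r|^2\,dt\geq c\,|\omega(\bar r,r)|\qquad\mbox{for all $r\in E^\omega\otimes\C$ and $a\in\R$.}$$
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Given $t_0$, choose a basis $q_1,\dots,q_k$ of $E$ such that $q_1,\dots,q_l$ span the kernel of the evaluation at $t_0$. The vectors $q_1'(t_0),\dots,q_l'(t_0)$ are linearly independent, and are orthogonal to $E(t_0)$ since $E$ is isotropic. Hence the vectors $q_j(t)/(t-t_0)$, $j\leq l$, together with $q_j(t)$, $j>l$, are linearly independent for $t\neq t_0$ close to $t_0$.

(2) Let $Y$ be the matrix with columns $q_1,\dots,q_k$. On a subinterval where $Y$ is injective we can write $r=Yu$ with $u$ of class $C^1$. Since $r\in E^\omega$ and $Y^TY'=Y'^TY$, we have $0=Y^Tr'-Y'^Tr=Y^TYu'$. Hence $u$ is constant and $r\in E$.

(3) We may assume that $a=0$. Neither side changes when an element of $E\otimes\C$ is added to $r$, so we may take $r$ to be a unit vector of $\C^{2m}$ orthogonal to $E$. Then $|\omega(\bar r,r)|\leq1$, and it suffices to bound the integral from below. Suppose it tends to zero along a sequence $(K_j,E_j,r_j)$. After passing to a subsequence, $K_j\to K$ in the weak-$*$ topology of $L^\infty([0,1])$, $E_j\to E$, and $r_j\to r$, where $r\in E^\omega\otimes\C$ is a unit vector orthogonal to $E$. The fundamental solutions are uniformly Lipschitz, and their uniform limits solve the integral equation for $K$. Hence the corresponding solutions converge uniformly on $[0,1]$. By (1), $\Pi_j(t)\to\Pi(t)$ for all but finitely many $t$. Thus $\Pi r=0$ almost everywhere, which contradicts (2).
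\end{proof}

\begin{lemma}\label{lemma: Lagrangian}
Suppose that the monodromy of $(T,O,K)$ has an invariant Lagrangian subspace. Then there is a continuous path of potentials $K^\eta$, $\eta\geq0$, with $K^0=K$, such that $(T,O,K^\eta)$ is hyperbolic for all small $\eta>0$. The difference $K^\eta-K$ is supported in $(0,T)$ and is smooth if $K$ is smooth.
\end{lemma}

\begin{proof}
Let the columns of $Y$ be a basis of the invariant Lagrangian $E$. By Lemma~\ref{lemma: isotropic}(1), $Y$ is invertible on some open interval in $(0,T)$, and there $Y'Y^{-1}$ is symmetric. Let $\phi$ be a smooth function of integral $1$ with compact support in this interval, and set
$$K^\eta=K-(\eta\phi'+\eta^2\phi^2)I-2\eta\phi\,Y'Y^{-1}.$$
Then $\exp(\eta\int_0^t\phi)\,Y(t)$ solves the equation with potential $K^\eta$ on $[0,T]$. The new monodromy therefore preserves $E\subset\R^{2m}$ and restricts to $e^\eta P|_E$. Its eigenvalues are those of $e^\eta P|_E$ and their inverses, and none has modulus $1$ for small $\eta>0$.
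\end{proof}

\begin{cor}\label{cor: scalar}
Given $T>0$ and an integer $j\geq1$, there are smooth $T$-periodic functions $k$, arbitrarily uniformly close to $(\pi j/T)^2$, such that the scalar system $(T,1,k)$ is hyperbolic of index $j$.
\end{cor}

\begin{proof}
The constant potential $(\pi j/T)^2$ has monodromy $(-1)^jI$, so Lemma~\ref{lemma: Lagrangian} applies. The index is an integer which is close to $j$ by Lemma~\ref{lemma: index}.
\end{proof}

\subsection{Long periods}

We first review some Krein theory; see \cite[Chapter~I]{Ek}. Let $Q$ be a linear symplectomorphism of $(V,\omega)$, $V\neq0$. It preserves the Hermitian form $G(v,w)=-i\,\omega(\bar v,w)$ on $V\otimes\C$. We call $Q$ {\em definite} if no eigenvector $v$ satisfies $G(v,v)=0$.

If $Q$ is not definite, then the real and imaginary parts of such an eigenvector span a nonzero invariant isotropic subspace of $V$.

Suppose that $Q$ is definite. Its eigenvalues have modulus $1$, since $Qv=zv$ implies $G(v,v)=|z|^2G(v,v)$. It is diagonalizable, since $Qv=zv$ and $v=(Q-z)w$ imply $G(v,v)=0$. Let $V_+$ be the sum of the eigenspaces on which $G$ is positive. As $G(\bar v,\bar v)=-G(v,v)$, we have $V\otimes\C=V_+\oplus\overline{V}_+$, and the spectra on the two summands are disjoint. In other words, the eigenvalues on $V_+$ can be written as $e^{i\varphi_j}$, where
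\begin{equation}\label{eqn: angles}
0<\varphi_j<2\pi\quad\mbox{and}\quad\varphi_j+\varphi_k\neq2\pi\quad\mbox{for all $j,k$.}
\end{equation}
This spectral splitting persists for nearby maps and depends analytically on them. In particular, definiteness is an open condition.

\begin{prop}\label{prop: Krein}
There are constants $C_1$ and $T_1$, depending only on $m$, such that every nondegenerate system $(T,O,K)$ with $\|K\|\leq3$ and $T\geq T_1$ has an admissible deformation of size at most $C_1/T$.
\end{prop}

\begin{proof}
Let $\theta_0=\pi/(c\lfloor T\rfloor)$, with $c$ as in Lemma~\ref{lemma: isotropic}, and choose $T_1\geq 1$ so that $m\theta_0<1$ for $T\geq T_1$. We prove the following:
\begin{itemize}
\item[($*$)] Suppose that $(T,O,K)$ is nondegenerate, $\|K\|<4-\theta_0$, and $E$ is an invariant isotropic subspace with $\dim E<m$. Then $K$ can be moved by at most $\theta_0$, through nondegenerate systems, so that the final monodromy has an invariant isotropic subspace strictly containing $E$.
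\end{itemize}
Starting from $E=0$ and applying ($*$) at most $m$ times, we obtain an invariant Lagrangian subspace. An arbitrarily short piece of the path from Lemma~\ref{lemma: Lagrangian} then completes the deformation, and the proposition follows.

\step{1} (Reduction). Consider the potentials $K+\theta\Pi$, with monodromies $P_\theta$. The elements of $E$ remain solutions, so $P_\theta|_E=P|_E$. Hence $P_\theta$ preserves $E^\omega$ and induces a symplectomorphism $Q_\theta$ of $V=E^\omega/E$. The eigenvalues of $P_\theta$ are those of $P|_E$, their inverses, and those of $Q_\theta$. It therefore suffices to find $|\theta_*|\leq\theta_0$ such that $Q_{\theta_*}$ is not definite and $1$ is not an eigenvalue of $Q_\theta$ for $\theta$ between $0$ and $\theta_*$. If $Q_0$ is not definite, we take $\theta_*=0$.

\step{2} (Speed of the eigenvalues). Consider an interval on which $Q_\theta$ is definite and $\|K+\theta\Pi\|\leq4$. In an analytic $G$-orthonormal frame, the restrictions of $Q_\theta$ to $V_+$ form an analytic family of unitary matrices. By Rellich's theorem~\cite[Chapter~II]{Ka}, their eigenvalues and eigenvectors can locally be chosen analytic in $\theta$. Let $e^{i\varphi(\theta)}$ be one such eigenvalue, let $v(\theta)\in E^\omega\otimes\C$ be an analytic lift of its eigenvector, and let $q_\theta$ be the solution with initial value $v(\theta)$. Writing a dot for $\partial_\theta$, the Jacobi equation gives $\frac{d}{dt}\omega(\bar q_\theta,\dot q_\theta)=-|\Pi q_\theta|^2$. Hence
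$$\omega\big(\overline{P_\theta v},\partial_\theta(P_\theta v)\big)-\omega(\bar v,\dot v)=-\int_0^T|\Pi q_\theta|^2\,dt.$$
Since $P_\theta v=e^{i\varphi}v$ modulo $E\otimes\C$, the left-hand side equals $i\dot\varphi\,\omega(\bar v,v)=-\dot\varphi\,G(v,v)$. Lemma~\ref{lemma: isotropic}(3) now yields
\begin{equation}\label{eqn: speed}
\dot\varphi\geq c\lfloor T\rfloor=\pi/\theta_0.
\end{equation}

\step{3} (Choice of direction). Let $\varphi_-\leq\varphi_+$ be the smallest and the largest of the angles $\varphi_j$. Suppose that $\varphi_-+\varphi_+<2\pi$ at $\theta=0$. We increase $\theta$ for as long as $Q_\theta$ is definite. By \eqref{eqn: angles} the inequality $\varphi_-+\varphi_+<2\pi$ persists, so by \eqref{eqn: speed} definiteness is first lost at some $\theta_*\leq\theta_0$. For $0\leq\theta<\theta_*$ we have
$$\varphi_-(0)\leq\varphi_j(\theta)\leq2\pi-\varphi_-(0),$$
and so $1$ is not an eigenvalue of $Q_\theta$ for any $\theta\in[0,\theta_*]$. If instead $\varphi_-+\varphi_+>2\pi$ at $\theta=0$, we decrease $\theta$. The same argument applies, with $2\pi-\varphi_+(0)\leq\varphi_j(\theta)\leq\varphi_+(0)$. This proves ($*$).
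\end{proof}

\subsection{Deformations between two barriers}

In this subsection we fix $T$ and $O$ and work in the separable Banach space $X=C^0([0,T],\Sym_m)$. The following lemma is a version of the von Neumann-Wigner noncrossing rule~\cite{NW}.

\begin{lemma}\label{lemma: codimension}
The set $Z=\{K\in X~|~\dim\ker A_K\geq2\}$ is contained in a countable union of smooth submanifolds of codimension $3$.
\end{lemma}

\begin{proof}
Let $Z_d\subset Z$ be the set where the kernel has dimension $d\geq2$. By separability, it suffices to show that $Z_d$ is contained in such a submanifold near each $K_*\in Z_d$. For $K$ near $K_*$, let $p_K$ be the spectral projection of $A_K$ for the $d$ eigenvalues near zero; it is smooth in $K$. Choose linearly independent $q_1,q_2\in\ker A_{K_*}$. The three functions
$$f_{ab}(K)=\langle A_Kp_Kq_a,p_Kq_b\rangle_{L^2},\qquad 1\leq a\leq b\leq2,$$
vanish on $Z_d$, and their differentials at $K_*$ are $B\mapsto-\int_0^T\langle Bq_a,q_b\rangle\,dt$.

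If these differentials were linearly dependent, then $\sum c_{ab}\,q_a\otimes q_b\equiv0$ for a nonzero symmetric matrix $(c_{ab})$. After a change of basis in the span of $q_1$ and $q_2$, this reads $q_1\otimes q_1+\kappa\, q_2\otimes q_2\equiv0$ with $\kappa\in\{0,1,-1\}$. If $\kappa\geq0$, then $q_1\equiv0$. If $\kappa=-1$, then $q_1(t)=\pm q_2(t)$ for every $t$, and the sign is constant on any interval where $q_1$ does not vanish. Both cases contradict the linear independence of the solutions $q_1$ and $q_2$.
\end{proof}

\begin{prop}\label{prop: barriers}
Let $K_-,K_+\in X$ be nondegenerate, of indices $i_-\geq1$ and $i_+$, and let
$$\KK=\{K\in X~|~K_-(t)<K(t)<K_+(t)\mbox{ for all $t$}\}.$$
Then every $K\in\KK$ has index in $[i_-,i_+]$, and for each $i$ the set $\KK_i$ of nondegenerate $K\in\KK$ of index $i$ is path connected.
\end{prop}

\begin{proof}
The first assertion follows from monotonicity. For $K\in\KK$ and $\tau\in[-1,1]$, let
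$$K^{[\tau]}=\begin{cases}K+\tau(K_+-K),&\tau\geq0,\\ K+\tau(K-K_-),&\tau\leq0.\end{cases}$$
This path goes from $K_-$ to $K_+$, it lies in $\KK$ for $|\tau|<1$, and each $\lambda_j$ is strictly decreasing along it.

Let $K_0,K_1\in\KK_i$ and $K_s=(1-s)K_0+sK_1$. Each of the two formulas defines a smooth map $(s,\tau,B)\mapsto(K_s+B)^{[\tau]}$ on $\R\times(-1,1)\times X$, and this map is a submersion since its derivative in $B$ is a nonzero multiple of the identity. The preimage of a submanifold of codimension $3$ projects to the factor $X$ by a Fredholm map of index $-1$, whose image is meager by the Sard-Smale theorem~\cite{Sm}. By Lemma~\ref{lemma: codimension}, there are thus arbitrarily small $B$ such that $(K_s+B)^{[\tau]}\notin Z$ for all $s$ and $\tau$. Since $\KK$ and $\KK_i$ are open, we may replace $K_s$ by $K_s+B$.

Now fix $s\in[0,1]$ and view $\lambda_i$ and $\lambda_{i+1}$ as functions of $\tau$ along $K_s^{[\tau]}$. Since $i_-\leq i\leq i_+$ and $K_-$ is nondegenerate, we have $\lambda_{i+1}>0$ at $\tau=-1$ and $\lambda_i<0$ at $\tau=1$. Let
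$$\tau_0=\inf\{\tau~|~\lambda_i<0\}<1,\qquad\tau_1=\sup\{\tau~|~\lambda_{i+1}>0\}>-1.$$
If $\tau_1\leq\tau_0$, then $\lambda_i=\lambda_{i+1}=0$ at $\tau_0$, which has been excluded. Hence the set of $\tau$ with $K_s^{[\tau]}\in\KK_i$ is the nonempty interval $(\tau_0,\tau_1)$. The set $\{(s,\tau)~|~K_s^{[\tau]}\in\KK_i\}$ is open in $[0,1]\times(-1,1)$ and has nonempty connected fibers over $[0,1]$. It is therefore path connected, and it contains $(0,0)$ and $(1,0)$.
\end{proof}

\section{Realizing a deformation by a change of metric}\label{section: realization}

In this section we fix the following data:
\begin{itemize}
\item a bumpy metric $g$ on $S^n$ with $\frac12g_*<g<2g_*$, and a number $L>0$;
\item the finite set $\Gamma$ of prime closed geodesics of length $\leq L$, with one parametrization chosen for each image;
\item a subset $\Gamma'\subset\Gamma$ and, for each $\gamma\in\Gamma'$, an admissible deformation $B^\gamma_s$ of its Jacobi system, of size at most $b$.
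\end{itemize}
We set $B^\gamma_s=0$ for $\gamma\notin\Gamma'$.

\subsection{The metrics $g_\nu$}\label{subsection: metrics}

The geodesics in $\Gamma$ have no tangencies with themselves or with each other. Hence each $\gamma\in\Gamma$, of length $\ell$, passes through a crossing at only finitely many times.

We first modify $B_s=B_s^\gamma$ as follows. We make it constant in $s$ near $s=0$ and $s=1$, mollify in $s$ and $t$ (after extending it by reflection), and multiply by a cutoff function $0\leq\rho(t)\leq1$ which vanishes near $0$, near $\ell$, and near the crossing times. This does not increase the size. The change can be made arbitrarily small in $L^1$, uniformly in $s$, so the deformation remains admissible. {\em From now on we assume that $B^\gamma_s(t)$ is smooth in $(s,t)$ and vanishes near these times.}

\begin{rmk}\label{rmk: smoothing}
If $K_\gamma+B_s$ is a continuous path in a set $\KK$ as in Proposition~\ref{prop: barriers}, then this property is preserved. Indeed, the mollifications converge uniformly, and $K_\gamma+\rho B_s$ is a pointwise convex combination of $K_\gamma$ and $K_\gamma+B_s$.
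\end{rmk}

Let $(t,x)$ be the Fermi coordinates along $\gamma$ given by the parallel frame. In these coordinates $g$ is Euclidean up to $O(|x|^2)$, and
$$g(\partial_t,\partial_t)=1-\langle K_\gamma(t)x,x\rangle+O(|x|^3).$$
We use a logarithmic cutoff as in \cite[Lemma~3.2]{Sh}. Choose a smooth function $\chi:\R\to[0,1]$ which equals $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. For $\nu\gg0$ let
$$\sigma_\nu(r)=\chi\big(\nu^{-1}\log(1/r)\big),\qquad h^\gamma_\nu(t,x)=\big\langle B^\gamma_{\sigma_\nu(|x|)}(t)\,x,x\big\rangle,$$
with $\sigma_\nu(0)=1$, and define
$$g_\nu=g-\sum_{\gamma\in\Gamma'}h_\nu^\gamma\,dt^2.$$
Each summand is smooth and is supported in the $e^{-\nu}$-neighborhood of a compact union of arcs of $\gamma$ without crossings. Hence, for $\nu\gg0$, the supports are disjoint and $g_\nu$ is a smooth metric. Moreover there is $r_0>0$, independent of $\nu\gg0$, such that the pullback of $g_\nu$ to the tube $\{|x|<r_0\}$ in the normal bundle of any $\gamma\in\Gamma$ is $g-h^\gamma_\nu dt^2$.

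In what follows, the constants in the $O$-terms depend on the data above, but not on $\nu$.

\begin{lemma}\label{lemma: metrics} $\mbox{}$
\begin{enumerate}
\item $g_\nu\to g$ in $C^1$, and $\limsup_\nu\|g_\nu-g\|_{C^2}\leq C_2b$, where $C_2$ depends only on $n$.
\item Each $\gamma\in\Gamma$ is a geodesic of $g_\nu$, with Jacobi system $(\ell,O_\gamma,K_\gamma+B_1^\gamma)$.
\item In Fermi coordinates, and with respect to the splitting \eqref{eqn: splitting},
$$\RR_{g_\nu}(t,x)=\RR_g(t,0)+\big(B^\gamma_{\sigma_\nu(|x|)}(t)\oplus0\big)+O(|x|+\nu^{-1}).$$
\end{enumerate}
\end{lemma}

\begin{proof}
Write $h=h_\nu^\gamma$ and $B=B^\gamma_{\sigma_\nu(|x|)}(t)$. Since $r|\sigma_\nu'(r)|+r^2|\sigma_\nu''(r)|=O(\nu^{-1})$, we have
\begin{equation}\label{eqn: derivatives}
\begin{gathered}
h,\ \partial_th,\ \partial_t^2h=O(|x|^2),\qquad\partial_t\partial_xh=O(|x|),\\
\partial_xh=2Bx+O(\nu^{-1}|x|),\qquad\partial_x^2h=2B+O(\nu^{-1}).
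\end{gathered}
\end{equation}
This gives (1). It also shows that, up to $O(|x|+\nu^{-1})$, the curvature tensor changes only through the terms which are linear in $\partial_x^2h$. Write $v=v_0\partial_t+v^\perp$ and $w=w_0\partial_t+w^\perp$. These terms change $\langle R(v,w)w,v\rangle$ by
$$w_0^2\langle Bv^\perp,v^\perp\rangle+v_0^2\langle Bw^\perp,w^\perp\rangle-2v_0w_0\langle Bv^\perp,w^\perp\rangle=\langle Bu,u\rangle,$$
where $u=v_0w^\perp-w_0v^\perp$ is the component of $v\wedge w$ in the first summand of \eqref{eqn: splitting}. This gives (3). Finally, $h=\langle B_1^\gamma x,x\rangle$ near $x=0$. The $1$-jet of the metric along $\gamma$ is thus unchanged and the last computation is exact there, which gives (2).
\end{proof}

\subsection{Closed geodesics of $g_\nu$}

\begin{prop}\label{prop: no new}
Let $L'\leq L$ and suppose that every $\gamma\in\Gamma'$ has length $>L'/2$. Then, for $\nu\gg0$, every closed geodesic of $g_\nu$ of length $\leq L'$ is an iterate of an element of $\Gamma$, up to parametrization.
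\end{prop}

\begin{proof}
Suppose that $\beta_\nu$ is a counterexample for a sequence $\nu\to\infty$. By Lemma~\ref{lemma: compactness} we may assume that $\beta_\nu$ converges in $C^1$ to an iterate of some $\gamma\in\Gamma$. If $\gamma\notin\Gamma'$, then $g_\nu=g$ on a fixed neighborhood of $\gamma$. So $\beta_\nu$ is a closed geodesic of $g$ of length $\leq L$, which contradicts the definition of $\Gamma$.

Hence $\gamma\in\Gamma'$, and the limit covers $\gamma$ only once since its length is at most $L'$. In Fermi coordinates $\beta_\nu$ is then the graph of a periodic function $x_\nu(t)$, with $0<\rho_\nu:=\|x_\nu\|_{C^1}\to0$. With $x^0=t$, the equation for a geodesic graph is
$$(x^a)''+\big(\Gamma^a_{jk}-(x^a)'\,\Gamma^0_{jk}\big)(x^j)'(x^k)'=0,\qquad a=1,\dots,m,$$
where we sum over $0\leq j,k\leq m$. By \eqref{eqn: derivatives}, all the Christoffel symbols of $g_\nu$ are $O(|x|)$, and
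$$(\Gamma^a_{00})_{a}=\big(K_\gamma+B^\gamma_{\sigma_\nu(|x|)}\big)x+O(\nu^{-1}|x|+|x|^2).$$
Therefore $y_\nu=x_\nu/\rho_\nu$ satisfies
\begin{equation}\label{eqn: rescaled}
y_\nu''+\big(K_\gamma+B^\gamma_{\sigma_\nu(|x_\nu|)}\big)y_\nu=O(\nu^{-1}+\rho_\nu).
\end{equation}
In particular $y_\nu$ is bounded in $C^2$. After passing to a subsequence, $y_\nu\to y$ in $C^1$, where $y$ is periodic and nonzero, and $\sigma_\nu(\rho_\nu)\to s\in[0,1]$. At each $t$ with $y(t)\neq0$,
$$\big|\sigma_\nu(|x_\nu(t)|)-\sigma_\nu(\rho_\nu)\big|\leq\nu^{-1}\max|\chi'|\cdot\big|\log|y_\nu(t)|\big|\to0.$$
Hence $B^\gamma_{\sigma_\nu(|x_\nu|)}y_\nu$ converges to $B^\gamma_sy$ at these $t$, and it trivially does so where $y(t)=0$. By dominated convergence in \eqref{eqn: rescaled}, $y$ is a periodic solution for the potential $K_\gamma+B_s^\gamma$. This contradicts admissibility.
\end{proof}

\begin{cor}\label{cor: doubling}
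Let $2L_0\leq L$ and $\mu(g,L_0)>0$, and let $\Gamma'$ be the set of nonhyperbolic elements of $\Gamma$ of length $\leq2L_0$. Then, for $\nu\gg0$,
$$\mu(g_\nu,2L_0)>0\qquad\mbox{and}\qquad\mu(g_\nu,L'')=\mu(g,L'')\quad\mbox{for all $L''\leq L_0$.}$$
\end{cor}

\begin{proof}
The elements of $\Gamma'$ have length $>L_0$. Apply Proposition~\ref{prop: no new} with $L'=2L_0$, together with Lemma~\ref{lemma: metrics}(2).
\end{proof}

\section{Construction of the metric}\label{section: construction}

In this section we prove Theorem~\ref{thm: main}, treating the short closed geodesics first.

\subsection{Short closed geodesics}

\begin{prop}\label{prop: short}
Given $0<\eps<\frac1{20}$ and $L>0$, there is a smooth metric $g$ on $S^n$ such that $\frac12g_*<g<2g_*$ and
$$\|g-g_*\|_{C^1}<\eps,\qquad\tfrac14-3\eps<\RR_g<\tfrac94+3\eps,\qquad\mu(g,L)>0.$$
\end{prop}

\begin{proof}
After increasing $L$ we may assume that $L=2\pi N_0$, where $N_0$ is a power of $2$.

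\step{1} (Barriers and models). Let $\eps'=\min(\eps,\frac1{4N_0})$. By Corollary~\ref{cor: scalar} there are smooth $2\pi$-periodic functions $k_\pm$ with
$$|k_--\tfrac14|<\eps',\qquad|k_+-\tfrac94|<\eps',$$
such that the scalar systems $(2\pi,1,k_-)$ and $(2\pi,1,k_+)$ are hyperbolic of indices $1$ and $3$. By Lemma~\ref{lemma: index}(1), their $N$th iterates have indices $N$ and $3N$.

For all integers $1\leq N\leq N_0$ and $N\leq j\leq3N$, there is a hyperbolic scalar system $(2\pi N,1,k_{N,j})$ of index $j$ with $k_-<k_{N,j}<k_+$. For $j=N$ and $j=3N$ we add a small constant of the appropriate sign to $k_-$ and $k_+$, respectively. For the other $j$ we have
$$\tfrac14+2\eps'\leq(j/2N)^2\leq\tfrac94-2\eps',$$
and we apply Corollary~\ref{cor: scalar}.

Every integer $i\in[mN,3mN]$ is a sum of $m$ integers in $[N,3N]$. Taking a diagonal matrix with entries $k_{N,j}$, we obtain a potential $D_{N,i}$ with $k_-<D_{N,i}<k_+$ such that $(2\pi N,I,D_{N,i})$ is hyperbolic of index $i$. There are finitely many of these systems, so we can fix $0<\eta\leq\frac1{4N_0}$ with the following properties:
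\begin{itemize}
\item[(a)] if $\|O-I\|<\eta$, then $(2\pi N,O,D_{N,i})$, $(2\pi N,O,k_-I)$ and $(2\pi N,O,k_+I)$ are hyperbolic, of indices $i$, $mN$ and $3mN$;
\item[(b)] if $|a-1|<\eta$, then $a^{-2}k_->\frac14-2\eps$ and $a^{-2}k_+<\frac94+2\eps$.
\end{itemize}

\step{2} (Controlled metrics). The closed geodesics of $g_*$ have lengths in $2\pi\Z$ and trivial holonomy. By Lemma~\ref{lemma: compactness}, there is an open $C^1$-ball $\mathcal{U}$ around $g_*$, of radius $<\eps$ and consisting of metrics strictly between $\frac12g_*$ and $2g_*$, such that every closed geodesic $\gamma$ of length $\ell\leq L$ of a smooth metric in $\mathcal{U}$ satisfies
$$\ell=2\pi Na,\qquad N\in\{1,\dots,N_0\},\qquad|a-1|<\eta,\qquad\|O_\gamma-I\|<\eta.$$
Since $\eta\leq\frac1{4N_0}$, the pair $(N,a)$ is unique, and the iterates of $\gamma$ of length $\leq L$ have the same $a$.

We say that $\gamma$ is {\em controlled} if, for some choice of initial point and orientation,
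\begin{itemize}
\item[(C1)] $k_-(t)<a^2K_\gamma(at)<k_+(t)$ for all $t$; and
\item[(C2)] $\|\RR_g-(K_\gamma\oplus I)\|<\eps$ along $\gamma$.
\end{itemize}
Since $k_\pm$ are $2\pi$-periodic, these conditions pass to iterates. A smooth metric $g\in\mathcal{U}$ is {\em controlled} if $\frac14-3\eps<\RR_g<\frac94+3\eps$ and all its closed geodesics of length $\leq L$ are controlled. The metric $g_*$ is controlled. By Lemma~\ref{lemma: compactness}, being controlled is a $C^2$-open condition on smooth metrics.

\step{3} (Induction). We claim that, if $2L_0\leq L$ and there is a controlled metric $g$ with $\mu(g,L_0)>0$, then there is a controlled metric $g'$ with $\mu(g',2L_0)>0$. Since $\mu(g_*,\pi)=\infty$, finitely many applications of the claim prove the proposition.

After a small perturbation we may assume that $g$ is bumpy. Let $\Gamma$ be the set of all prime closed geodesics of length $\leq L$, parametrized so that (C1) holds, and let $\Gamma'$ be as in Corollary~\ref{cor: doubling}. For $\gamma\in\Gamma'$, the rescaled system $(2\pi N,O_\gamma,a^2K_\gamma(a\,\cdot))$ is nondegenerate and lies strictly between the barriers $k_\pm I$. By (a) and Proposition~\ref{prop: barriers}, its index $i$ belongs to $[mN,3mN]$, and it is connected to the hyperbolic potential $D_{N,i}$ through nondegenerate potentials between the barriers. Scaling back and using Remark~\ref{rmk: smoothing}, we obtain an admissible deformation $B_s^\gamma$, prepared as in Section~\ref{subsection: metrics}, such that
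\begin{equation}\label{eqn: between}
k_-(t)<a^2(K_\gamma+B_s^\gamma)(at)<k_+(t)\qquad\mbox{for all $s$ and $t$.}
\end{equation}
This also holds for $\gamma\in\Gamma\setminus\Gamma'$, where $B_s^\gamma=0$. By compactness, the inequalities \eqref{eqn: between} and (C2) hold with a uniform margin for all $\gamma\in\Gamma$.

Let $g_\nu$ be the resulting metrics. For $\nu\gg0$ we have $g_\nu\in\mathcal{U}$ by Lemma~\ref{lemma: metrics}(1), and $\mu(g_\nu,2L_0)>0$ by Corollary~\ref{cor: doubling}. It remains to check that $g_\nu$ is controlled.

Outside the support of $g_\nu-g$ the curvature is unchanged. On the support, Lemma~\ref{lemma: metrics}(3) and (C2) show that, for $\nu\gg0$, the eigenvalues of $\RR_{g_\nu}$ are within $\eps$ of those of $(K_\gamma+B^\gamma_s)(t)\oplus I$, for some $\gamma$, $s$ and $t$. By \eqref{eqn: between} and (b), they lie in $(\frac14-3\eps,\frac94+3\eps)$.

Next suppose that, for a sequence $\nu\to\infty$, the metric $g_\nu$ has a closed geodesic $\beta_\nu$ of length $\leq L$ which is not controlled. By Lemma~\ref{lemma: compactness} we may assume that $\beta_\nu$, suitably parametrized, converges in $C^1$ to an iterate of some $\gamma\in\Gamma$. In particular its number $a$ converges to that of $\gamma$. By Lemma~\ref{lemma: metrics}(3) there are functions $s_\nu(t)\in[0,1]$ such that, uniformly in $t$,
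$$\RR_{g_\nu}(\beta_\nu(t))=\RR_g(\gamma(t))+\big(B^\gamma_{s_\nu(t)}(t)\oplus0\big)+o(1).$$
Since $\beta_\nu'\to\gamma'$, taking the first diagonal block gives
$$K_{\beta_\nu}(t)=K_\gamma(t)+B^\gamma_{s_\nu(t)}(t)+o(1).$$
Hence \eqref{eqn: between} implies (C1) for $\beta_\nu$ when $\nu\gg0$. The two formulas also show that $\RR_{g_\nu}-(K_{\beta_\nu}\oplus I)$ converges uniformly to $\RR_g-(K_\gamma\oplus I)$, which gives (C2). This is a contradiction, and the claim follows.
\end{proof}

\subsection{Long closed geodesics}

The remaining geodesics are treated in dyadic blocks, following the scheme of \cite{Sh,Wa}, with Proposition~\ref{prop: Krein} as the linear estimate.

\begin{prop}\label{prop: long}
Let $g$ be a smooth metric on $S^n$ with $\frac12g_*<g<2g_*$ and $\delta<\RR_g<\Delta$, where $0<\delta<\Delta\leq\frac52$. Suppose that $\mu(g,L)>0$ for some $L\geq\max(T_1,8C_1)$. Then, for every $\eta>0$, there is a $C^2$ metric $g_\infty$ with only hyperbolic closed geodesics such that
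$$\|g_\infty-g\|_{C^1}\leq\eta,\qquad\delta-4C_1/L\leq\RR_{g_\infty}\leq\Delta+4C_1/L.$$
\end{prop}

\begin{proof}
We may assume that all metrics within $C^1$-distance $\eta$ of $g$ lie strictly between $\frac12g_*$ and $2g_*$. Let $L_k=2^kL$ and $c_k=\sum_{j=0}^{k-1}2C_1/L_j$, so that $c_k\leq4C_1/L\leq\frac12$.

\step{1} (The sequence). We construct smooth metrics $g^{(k)}$ with $g^{(0)}=g$ and $\mu(g^{(k)},L_k)>0$. Once $g^{(k)}$ is given, we fix two positive numbers $\mu_k$ and $\eta_k$. The first satisfies $\mu_k<\mu(g^{(k)},L_k)$. The second is so small that, for any $C^2$ metric within $C^1$-distance $\eta_k$ of $g^{(k)}$, every closed geodesic of length $\leq L_k$ is $2^{-k}$-close, in initial vector and in length, to a closed geodesic of $g^{(k)}$. Such an $\eta_k$ exists by Lemma~\ref{lemma: compactness}. We require the following for all $k$:
\begin{enumerate}
\item[(i)] $\delta-c_k<\RR_{g^{(k)}}<\Delta+c_k$;
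\item[(ii)] $\mu(g^{(k)},L_j)>\mu_j$ for $j\leq k$;
\item[(iii)] $\|g^{(k+1)}-g^{(k)}\|_{C^2}\leq(C_1C_2+1)/L_k$;
\item[(iv)] $\|g^{(k+1)}-g^{(k)}\|_{C^1}\leq2^{-k-1}\min(\eta,\eta_0,\dots,\eta_k)$.
\end{enumerate}

Suppose that $g^{(k)}$ has been constructed. We first replace it by a very close bumpy metric; this preserves the open conditions (i) and (ii). The nonhyperbolic prime closed geodesics of length $\leq L_{k+1}$ have length $>L_k\geq T_1$, and their potentials have norm at most $3$ by (i). Proposition~\ref{prop: Krein} gives admissible deformations of size at most $C_1/L_k$. We apply Section~\ref{section: realization} with the length bound $L_{k+1}$, and let $g^{(k+1)}$ be the metric $g_\nu$ for $\nu\gg0$. Then (i), (iii) and (iv) follow from Lemma~\ref{lemma: metrics}. Corollary~\ref{cor: doubling} shows that (ii) is preserved and that $\mu(g^{(k+1)},L_{k+1})>0$.

\step{2} (The limit). By (iii), the metrics $g^{(k)}$ converge in $C^2$ to a metric $g_\infty$. It satisfies the two required estimates by (i) and (iv). Also $\|g_\infty-g^{(k)}\|_{C^1}\leq\eta_k$ for all $k$ by (iv).

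Let $\beta$ be a closed geodesic of $g_\infty$ of length $\ell$, and fix $j$ with $L_j\geq\ell+1$. By the choice of $\eta_k$, there are closed geodesics $\beta_k$ of $g^{(k)}$, $k\geq j$, which have length $\leq L_j$ and converge to $\beta$. Their monodromies converge to that of $\beta$ by Lemma~\ref{lemma: compactness}. By (ii) we have $\mu(\beta_k)>\mu_j$. Hence $\mu(\beta)\geq\mu_j>0$ and $\beta$ is hyperbolic.
\end{proof}

\subsection{Proof of Theorem~\ref{thm: main}}

Let $0<\eps<\frac1{20}$, and choose $L\geq\max(T_1,8C_1)$ with $4C_1/L<\eps$. We apply Proposition~\ref{prop: long}, with $\eta=\eps$, to the metric given by Proposition~\ref{prop: short}. The result is a $C^2$ metric $g$ with only hyperbolic closed geodesics, such that $\|g-g_*\|_{C^1}<2\eps$ and $\frac14-4\eps<\RR_g<\frac94+4\eps$. Since $\eps$ is arbitrarily small, the theorem follows. \qed

\section{Optimality of the bounds}\label{section: optimality}

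In this section we prove Theorem~\ref{thm: sharp} by comparing the index of a closed geodesic with its length, as in \cite{Th,BTZ}.

\subsection{Morse theory}

Let $\Lambda$ be the space of $H^1$ loops $c:\R/\Z\to S^n$ and let
$$\Lambda^a_g=\Big\{c\in\Lambda~\Big|~\int_0^1|c'|_g^2\,dt\leq a^2\Big\}.$$
We use homology with $\Z/2\Z$ coefficients and the following two standard facts~\cite{Kl}.
\begin{itemize}
\item[(M1)] Let $g$ be smooth, let $0<a<b$ not be lengths of closed geodesics, and suppose that the closed geodesics with lengths in $[a,b]$ are nondegenerate. If $H_d(\Lambda_g^b,\Lambda_g^a)\neq0$, then one of them has index $d$ or $d-1$.
\item[(M2)] The great circles form a nondegenerate critical manifold for $g_*$, which has index $m$ and is diffeomorphic to the unit tangent bundle $T^1S^n$. Hence, for $0<a<2\pi<b<4\pi$,
$$H_d(\Lambda_{g_*}^b,\Lambda_{g_*}^a)\simeq H_{d-m}(T^1S^n),$$
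and the inclusions between such pairs induce isomorphisms.
\end{itemize}
Since $T^1S^n$ is a closed manifold of dimension $2m+1$, the group in (M2) is nonzero for $d=m$ and for $d=3m+1$.

\subsection{Proof of Theorem~\ref{thm: sharp}}

Choose $\eta>0$ so that
\begin{equation}\label{eqn: eta}
e^{5\eta}<2,\qquad2e^{-4\eta}\sqrt{\tfrac14+\tfrac\eps2}>1,\qquad2e^{4\eta}\sqrt{\tfrac94-\tfrac\eps2}<3,
\end{equation}
and so that the interval $J=[2\pi e^{-4\eta},2\pi e^{4\eta}]$ lies within $\eps$ of $2\pi$. We take the neighborhood defined by $e^{-2\eta}g_*<g<e^{2\eta}g_*$.

Let $g$ be a $C^2$ metric in this neighborhood which satisfies one of the two curvature conditions, and suppose that all its closed geodesics with lengths in $J$ are hyperbolic. By Lemma~\ref{lemma: compactness} the last property is $C^2$-open. We may therefore assume that $g$ is smooth, after replacing $\eps$ by $\frac\eps2$ in the curvature condition. There are then finitely many closed geodesics with lengths in $J$, so we can choose $a\in[2\pi e^{-4\eta},2\pi e^{-2\eta}]$ and $b\in[2\pi e^{2\eta},2\pi e^{4\eta}]$ which are not lengths of closed geodesics. We have inclusions
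$$\big(\Lambda_{g_*}^{2\pi e^{\eta}},\Lambda_{g_*}^{2\pi e^{-5\eta}}\big)\subset\big(\Lambda_g^b,\Lambda_g^a\big)\subset\big(\Lambda_{g_*}^{2\pi e^{5\eta}},\Lambda_{g_*}^{2\pi e^{-\eta}}\big),$$
whose composition induces an isomorphism by (M2). Thus $H_d(\Lambda_g^b,\Lambda_g^a)\neq0$ for $d=m$ and $d=3m+1$. By (M1) there are closed geodesics $\gamma_-$ and $\gamma_+$, with lengths in $J$, such that $\ind\gamma_-\leq m$ and $\ind\gamma_+\geq3m$. Both are hyperbolic.

If $\sec_g\geq\frac14+\frac\eps2$, then Lemma~\ref{lemma: index}(2) and \eqref{eqn: eta} give $\ind\gamma_->m$. If $\sec_g\leq\frac94-\frac\eps2$, then Lemma~\ref{lemma: index}(3) and \eqref{eqn: eta} give $\ind\gamma_+<3m$. In either case we have a contradiction. \qed

\end{document}
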